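\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}\newcommand{\TT}{\mathbb T}\newcommand{\GG}{\mathbb G}
\newcommand{\E}{\mathbb E}\newcommand{\A}{\mathbf A}
\newcommand{\cL}{\mathcal L}\newcommand{\cN}{\mathcal N}\newcommand{\cT}{\mathcal T}
\newcommand{\cP}{\mathcal P}\newcommand{\cZ}{\mathcal Z}
\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Pic}{Pic}\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\vol}{vol}
\newtheorem{theorem}{Theorem}\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\title{Mean values of multivariable multiplicative functions under linear relations and applications to Manin's conjecture for varieties with a torus action}
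\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We find the mean values of a class of multivariable multiplicative functions over the integer solutions, in boxes, of a system $y_{i1}\cdots y_{ik_i}=L_i(x)$ involving any number of linear forms. As an application, we prove the Manin--Peyre conjecture, and the Batyrev--Manin conjecture for every big line bundle, for smooth projective varieties over $\Q$ with a split torus action whose quotient is a projective space and whose divisorial fibres are reduced and split only over rational hyperplanes. This includes all split actions of complexity one with reduced fibres, whatever the number of degenerate fibres.
\end{abstract}

\section{Introduction}

Two statements lie behind this paper, a theorem and a conjecture. For a large class of nonnegative multiplicative functions $f$ of $n$ variables, D.~Essouabri, C.~Salinas Zavala and L.~T\'oth \cite{EST} proved formulas of the shape
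$$\sum_{m_1,\dots,m_n\le x}f(m_1,\dots,m_n)=x^{c}\,Q(\log x)+O(x^{c-\mu}),$$
with $Q$ a polynomial. They continue the multiple zeta function of $f$ by means of its Euler product, and then apply the Tauberian theorems of R.~de la Bret\`eche \cite{Br1} and of Essouabri \cite{Es}.

These Tauberian theorems are tools for the conjecture of Manin \cite{FMT,BM}. For a suitable projective variety $X$, a big line bundle $\cL$ and a suitable open set $U\subset X$, it predicts that
\begin{equation}\label{manin}
N_U(\cL;B):=\#\{P\in U(\Q): H_\cL(P)\le B\}\sim c\,B^{a(\cL)}(\log B)^{b(\cL)-1},\qquad c>0.
\end{equation}
For $\cL=-K_X$ the value of $c$ was predicted by E.~Peyre \cite{Pe1}. The toric case is due to V.~Batyrev and Y.~Tschinkel \cite{BT1,BT2}; see also P.~Salberger \cite{Sa} and de la Bret\`eche \cite{Br2}. There the Cox coordinates of a point are independent, which is why multiplicative functions and Euler products suffice.

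The next case is that of a torus acting with orbits of positive codimension, called the complexity of the action. By J.~Hausen and H.~S\"u\ss{} \cite{HS}, in complexity one the Cox coordinates satisfy linear relations between monomials, one monomial for each degenerate fibre of the quotient map to $\PP^1$. The same holds in higher complexity when the quotient is a projective space and the degeneration takes place along hyperplanes; see \cite{HHW}. The relations destroy the Euler product.

Many varieties with a single relation have been treated, notably by V.~Blomer, J.~Br\"udern and Salberger \cite{BBS}, by Blomer and Br\"udern \cite{BB}, and by Blomer, Br\"udern, U.~Derenthal and G.~Gagliardi \cite{BBDG}. D.~Loughran \cite{Lo} treated a surface with four degenerate fibres. Harmonic analysis applies when a larger group has a dense orbit; see \cite{FMT,CT} and the recent preprint \cite{Hom}. For conic bundles with arbitrarily many rational degenerate fibres, T.~Browning, L.~Matthiesen and A.~Skorobogatov \cite{BMS} showed that the Brauer--Manin obstruction controls weak approximation. To our knowledge, \eqref{manin} was open even for surfaces with a $\GG_m$-action and many degenerate fibres.

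In Theorem~\ref{t1} we obtain mean values of multivariable multiplicative functions whose variables are bound by any number of linear relations between disjoint squarefree monomials. {\it From it we deduce, in Theorem~\ref{t2}, formula \eqref{manin} for every big line bundle, together with Peyre's constant and equidistribution, on all varieties with a reduced torus action} (Definition~\ref{d3}). Theorem~\ref{t3} counts points with all their heights prescribed, as proposed by Peyre \cite{Pe2}; N.~Bongiorno \cite{Bo1,Bo2} did this for toric varieties and related it to \eqref{manin}. {\it Corollary~\ref{c1} settles the split actions of complexity one with reduced fibres}, and Corollaries~\ref{c2} and~\ref{c3} give explicit examples.

The main step is to show that the number of solutions in a box hardly changes when all factors but one in each monomial are shrunk to a small power of the monomial. In the new box the count is the mean value of a multiplicative function of independent variables. Matthiesen's theorem on correlations of the divisor function \cite{Mat} does not give this comparison, since confining a divisor to a dyadic range costs a logarithm. We rely instead on the inverse theorem of J.~Leng, A.~Sah and M.~Sawhney \cite{LSS} and on Leng's equidistribution theorem \cite{Le}.

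We claim no novelty for the method of \S\S3.1--3.2. It adapts the bilinear argument of B.~Green and T.~Tao \cite{GT3}, made efficient in \cite{Le} (see also \cite{TW,Te}), and the ``stashing'' device of F.~Manners \cite{Man}; compare \cite{TT}.

\subsection{Notations}
\begin{enumerate}
\item $[N]$ is the set of integers in $[1,N]$, $e(t)=e^{2\pi it}$, $\tau_k$ is the $k$-fold divisor function, and $\E$ denotes an average. Products and quotients of vectors are taken coordinatewise.
\item Implied constants may depend on the system, the variety, the metrics and the test functions, but not on the box.
\item For a variety $X$, $\rho$ is the rank of $\Pic X$ and $K=K_X$. We write $\sigma\subset\Hom(\Pic X,\R)$ for the dual of the effective cone, $d\beta$ for the Lebesgue measure normalized by $\Hom(\Pic X,\Z)$, and
$$\alpha(X)=\frac1{(\rho-1)!}\int_\sigma e^{\la K,\beta\ra}\,d\beta.$$
\item For $\cL$ big, $a(\cL)$ is the least $a$ for which $a\cL+K$ lies in the effective cone, and $b(\cL)$ is the codimension of the smallest face containing $a(\cL)\cL+K$.
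\item An adelic metric on $-K$ gives local measures $\omega_v$ and the Tamagawa measure $\tau=\omega_\infty\prod_p(1-1/p)^\rho\omega_p$ on $X(\A)$, as in \cite{Pe1}.
\end{enumerate}

\section{A class of systems and of varieties, and statement of the main results}

\subsection{Systems, weights and reduced torus actions}

\begin{definition}\label{d1}
A system consists of integers $r\ge m\ge2$, $k_0\ge0$, $k_1,\dots,k_r\ge1$, and nonzero, pairwise non-proportional linear forms $L_1,\dots,L_r$ that map $\Z^m$ isomorphically onto a primitive sublattice of $\Z^r$. We also allow $r=m=0$. Put $k=k_0+\dots+k_r$, and let $Y$ be the scheme of vectors $y=(y_\nu)$, $\nu=(i,j)$, $0\le i\le r$, $1\le j\le k_i$, such that
\begin{equation}\label{sys}
y_{i1}\cdots y_{ik_i}=L_i(x)\qquad(1\le i\le r)
\end{equation}
for some $x$, necessarily unique. Let $Y^\circ$ be the part where no coordinate vanishes.
\end{definition}

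The coordinates $y_{0j}$ are free. For each place $v$, let $\varpi_v$ be the measure on $Y(\Q_v)$, carried by $Y^\circ$, attached to the form
$$\varpi=dx\wedge\bigwedge_{j\le k_0}dy_{0j}\wedge\bigwedge_{i\ge1}\ \bigwedge_{j<k_i}\frac{dy_{ij}}{y_{ij}}.$$
Up to sign, $\varpi$ does not depend on the order of the factors in \eqref{sys}. A real vector $T=(T_\nu)$ is {\it admissible} if all $T_\nu\ge1$ and $N=\prod_jT_{ij}$ is the same for $i=1,\dots,r$. We then put $V(T)=N^m\prod_jT_{0j}$.

\begin{definition}\label{d2}
A weight consists of a finite set $S$ of primes, a bounded compactly supported function $\phi$ on $Y(\R)\times\prod_{p\in S}Y(\Z_p)$, and functions $f_p:Y(\Z_p)\to[-1,1]$ for $p\notin S$. We require that $\phi$ and the $f_p$ be continuous almost everywhere, and that $f_p(y)=1$ whenever $p$ divides at most one coordinate of $y$. We put $f=\prod_{p\notin S}f_p$.
\end{definition}

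For instance, $f$ may be any multiplicative function of the $|y_\nu|$, with values in $[-1,1]$, that equals $1$ at pairwise coprime arguments.

\begin{definition}\label{d3}
Let $X$ be a smooth, projective, geometrically integral variety over $\Q$ with an effective action of a split torus $\TT$. Suppose that $\Q(X)^\TT$ is the function field of $\PP^{m-1}$, $m\ge2$, and let $\pi:X\dashrightarrow\PP^{m-1}$ be the quotient map. The action is reduced if, over $\overline\Q$:
\begin{enumerate}
\item $\pi$ maps no prime divisor into a subvariety of codimension at least $2$;
\item $\pi^*Z$ is reduced for every prime divisor $Z$ of $\PP^{m-1}$;
\item there are rational hyperplanes $H_1,\dots,H_r$ such that $\pi^*Z$ is irreducible for every other $Z$, and the components of each $\pi^*H_i$ are defined over $\Q$.
\end{enumerate}
\end{definition}

The hyperplanes need not be in general position. Adding some if necessary, we assume that $\bigcap H_i=\emptyset$. Let $D_{i1},\dots,D_{ik_i}$ be the components of $\pi^*H_i$, and let $D_{01},\dots,D_{0k_0}$ be the $\TT$-invariant prime divisors that dominate $\PP^{m-1}$. We put $U=X\setminus\bigcup_\nu D_\nu$.

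\subsection{Statement of the main results}

The analytic content of the paper is the following mean value theorem.

\begin{theorem}\label{t1}
Fix a system.
\begin{enumerate}
\item Uniformly for admissible $T$,
$$\#\{y\in Y^\circ(\Z):|y_\nu|\le T_\nu\text{ for all }\nu\}\ll V(T).$$
\item For every weight, as $\min_\nu T_\nu\to\infty$ with $T$ admissible,
$$\frac1{V(T)}\sum_{y\in Y^\circ(\Z)}\phi(y/T,y)f(y)\longrightarrow
\int\phi\;d\varpi_\infty\prod_{p\in S}d\varpi_p\ \cdot\prod_{p\notin S}\int_{Y(\Z_p)}f_p\,d\varpi_p .$$
The factors of the Euler product are $1+O(p^{-2})$.
\end{enumerate}
\end{theorem}

Nothing is assumed about the relative sizes of the $T_\nu$ beyond admissibility. This uniformity gives the next two theorems.

\begin{theorem}\label{t2}
Let $X$ have a reduced torus action. Then $-K$ is big, and the following hold.
\begin{enumerate}
\item For every big line bundle $\cL$ with an adelic metric there is $c>0$ such that
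$$N_U(\cL;B)\sim c\,B^{a(\cL)}(\log B)^{b(\cL)-1}\qquad\text{as }B\to\infty.$$
\item For every adelic metric on $-K$ and every continuous function $\varphi$ on $X(\A)$,
$$\sum_{P\in U(\Q),\ H_{-K}(P)\le B}\varphi(P)=\Big(\alpha(X)\int\varphi\,d\tau+o(1)\Big)B(\log B)^{\rho-1}.$$
\end{enumerate}
\end{theorem}

Here $X$ is rational and the Galois action on its Picard group is trivial, so $\alpha(X)\tau(X(\A))$ is Peyre's constant.

\begin{theorem}\label{t3}
Let $X$ have a reduced torus action. Choose adelic metrics on a basis of $\Pic X$, and let $\mathbf h:X(\Q)\to\Hom(\Pic X,\R)$ be the resulting logarithmic height. If $\mathcal D$ is a bounded Jordan measurable set of positive measure, then
$$\#\{P\in U(\Q):\mathbf h(P)\in\beta+\mathcal D\}\sim\tau(X(\A))\int_{\beta+\mathcal D}e^{\la-K,\gamma\ra}d\gamma
\qquad\text{as }\min_\nu\la D_\nu,\beta\ra\to\infty .$$
\end{theorem}

\begin{remark}
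Multiple fibres, which put exponents into \eqref{sys}, and non-split tori are not covered. We give no error term in Theorem~\ref{t2}, and we identify the constant $c$ only for $\cL=-K$.
\end{remark}

\subsection{Applications}

\subsubsection{Torus actions of complexity one}

\begin{corollary}\label{c1}
Let $X$ be a smooth projective variety over $\Q$ with an effective action of a split torus of dimension $\dim X-1$, with rational quotient $\PP^1$. Suppose that all fibres of $X\dashrightarrow\PP^1$ are reduced, and that the components of the geometrically reducible ones are defined over $\Q$. Then the conclusions of Theorems~\ref{t2} and~\ref{t3} hold for $X$.
\end{corollary}

By \cite{HS}, the multiplicity of a component of a fibre is the order of its generic isotropy group. So the fibres are reduced exactly when these groups are trivial.

\subsubsection{Conic bundles degenerating along a hyperplane arrangement}

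Let $H_1,\dots,H_r$ be distinct rational hyperplanes of $\PP^{m-1}$, let $l\in\Z$, and let $X_0=\PP(\mathcal O\oplus\mathcal O(l))$, with disjoint sections $E_0$ and $E_\infty$. For $i=1,\dots,r$, obtain $X_i$ from $X_{i-1}$ by blowing up the preimage of $H_i$ in the strict transform of $E_0$.

\begin{corollary}\label{c2}
For all $m\ge2$, $r$ and $l$, the conclusions of Theorems~\ref{t2} and~\ref{t3} hold for $X_r$. In particular,
$$N_U(-K;B)\sim\alpha(X_r)\,\tau(X_r(\A))\,B(\log B)^{r+1}.$$
\end{corollary}

For $m=2$, $r\ge3$ and $0<l<r$, both sections have negative self-intersection, and the connected automorphism group of $X_r$ is $\GG_m$. So no connected group has a dense orbit. The surface of \cite{Lo} is a case with $r=4$, $l=2$.

\subsubsection{Arithmetic progressions in the multiplication table}

\begin{corollary}\label{c3}
For every $r\ge3$, the number of $(u_1,v_1,\dots,u_r,v_r)\in[B]^{2r}$ such that $u_1v_1,\dots,u_rv_r$ is an arithmetic progression is asymptotic to $C_rB^4$, with $C_r>0$.
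\end{corollary}

The constants in Corollary~\ref{c2} (for $m=2$) and in Corollary~\ref{c3} are computed in \S6.

\section{Proof of Theorem \ref{t1}}

\subsection{Results on nilsequences}

We use the definitions of \cite[\S2]{Le} and fix a bound for the degree of all filtrations. For $R\ge2$, let $\cN_s(R)$ be the set of sequences $F(g(n)\Gamma)$ such that $G/\Gamma$ has step at most $s$, dimension at most $R$ and complexity at most $e^R$, $g$ is a polynomial sequence, and $\|F\|_{\rm Lip}\le e^R$. The elements of $\cN_0(R)$ are constants.

The symbol $R^+$ stands for a power $R^C$, where $C$ depends only on the fixed data and may change at each occurrence. We write $G_{(s)}$ for the $s$-th term of the lower central series. A function $F$ has {\it frequency} $\xi$ if $F(zx)=e(\xi(z))F(x)$ for $z\in G_{(s)}$. The two results we quote read as follows in this notation.

\medskip\noindent{\bf Theorem A} (\cite[Theorem 1.2]{LSS}).
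{\it If $|h|\le1$ and $\|h\|_{U^{s+1}[N]}\ge e^{-R}$, then $|\E_{n\in[N]}h(n)\chi(n)|\ge e^{-R^+}$ for some $\chi\in\cN_s(R^+)$ of degree $s$.}

\medskip\noindent{\bf Theorem B} (the main theorem of \cite{Le}).
{\it Let $G/\Gamma$ have step $s$, dimension at most $R$ and complexity at most $e^R$. Let $\|F\|_{\rm Lip}\le e^R$, and let $F$ have frequency $\xi\neq0$ of size at most $e^R$. Suppose that $g:\Z^l\to G$ is a polynomial sequence and that the average of $F(g(\vec n)\Gamma)$ over $[N_1]\times\dots\times[N_l]$ has modulus at least $e^{-R}$. Then either $\min N_i\le e^{R^+}$, or there are at most $\dim G$ horizontal characters $\eta_i$, of size at most $e^{R^+}$, such that $\|\eta_i\circ g\|_{C^\infty[\vec N]}\le e^{R^+}$ and}
\begin{equation}\label{comm}
\xi([w_1,\dots,w_s])=0\qquad\text{for all }w_1,\dots,w_s\in G':=\bigcap_i\ker\eta_i .
\end{equation}

We also use the following standard facts from \cite{GT2}, with the dependence on the dimension worked out in \cite[Appendices A and B]{Le}.
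\begin{enumerate}
\item[(a)] Bounded products of elements of $\cN_s(R)$, and their affine reparametrizations, lie in $\cN_s(R^+)$. At the same cost one may assume that $g(0)$ is the identity.
\item[(b)] Up to a uniform error $e^{-R}$, a function of Lipschitz norm at most $e^R$ is a sum of at most $e^{R^+}$ functions having a frequency. Their Lipschitz norms and frequencies are bounded by $e^{R^+}$.
\item[(c)] Suppose that $g(0)$ is the identity, and that the sizes of the $\eta_i$ and the norms $\|\eta_i\circ g\|_{C^\infty[N]}$ are at most $e^R$. Then $g=\epsilon g'\gamma$, where $\epsilon$ is $(e^{R^+},N)$-smooth, $g'$ is a polynomial sequence in $\bigcap\ker\eta_i$, and $\gamma(n)\Gamma$ has period at most $e^{R^+}$.
\item[(d)] Translating by an element of size at most $e^R$, restricting to an $e^R$-rational subgroup, or passing to the quotient by such a normal subgroup, leaves complexities and Lipschitz norms bounded by $e^{R^+}$.
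\end{enumerate}

\begin{lemma}\label{l1}
Let $F(g(n)\Gamma)\in\cN_s(R)$, $s\ge1$, where $F$ has frequency $\xi$. Suppose that $g$ and the $\eta_i$ satisfy \eqref{comm} and the hypotheses of {\rm(c)}. Then $[N]$ splits into at most $e^{R^+}$ arithmetic progressions, on each of which $F(g(n)\Gamma)$ is within $e^{-R}$ of an element of $\cN_{s-1}(R^+)$.
\end{lemma}

\begin{proof}
Apply (c). Split $[N]$ into at most $e^{R^+}$ progressions on which $\gamma(n)\Gamma=\gamma_0\Gamma$ is constant and $\epsilon(n)$ stays within $e^{-2R}$ of a point $\epsilon_0$. Take $\gamma_0$ in the standard fundamental domain. On such a progression, $F(g(n)\Gamma)$ is within $e^{-R}$ of
$$F\big(\epsilon_0\gamma_0\cdot\gamma_0^{-1}g'(n)\gamma_0\,\Gamma\big).$$
The group $G'$ contains $[G,G]$, so it is normal and $\gamma_0^{-1}g'\gamma_0$ is a polynomial sequence in $G'$. By \eqref{comm}, the function $x\mapsto F(\epsilon_0\gamma_0x\Gamma)$ on $G'/(G'\cap\Gamma)$ is invariant under $G'_{(s)}$. It therefore descends to a nilmanifold of step at most $s-1$, and (d) gives the bounds.
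\end{proof}

\subsection{Two lemmas on bilinear sums}

Fix $\theta>0$. We call a function $h$ on $[N]$ {\it $\theta$-balanced} if it has these two properties:
\begin{itemize}
\item $h=\alpha_1*\beta_1-\alpha_2*\beta_2$, where $\alpha_l$ and $\beta_l$ are bounded by $\tau_k$ and supported in $[A_l]$ and $[B_l]$, with $A_l,B_l\ge N^\theta$ and $N/4\le A_lB_l\le N$;
\item $|\sum_{n\in\cP}h(n)|\le N^{1-\theta}$ for every arithmetic progression $\cP\subset[N]$.
\end{itemize}
We shall often use that $\E_{n\in[N]}\tau_k(n)^u\ll(\log N)^{O(1)}$ for fixed $u$. Such factors are smaller than $e^R$ when $R$ is a fixed positive power of $\log N$ and $N$ is large.

\begin{lemma}\label{l2}
There is $c>0$ such that, for large $N$ and $R=(\log N)^c$,
$$\Big|\sum_{n\in\cP}h(n)\chi(n)\Big|\le Ne^{-R}$$
for every $\theta$-balanced $h$, every progression $\cP\subset[N]$ and every $\chi\in\cN_s(R)$.
\end{lemma}

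\begin{proof}
We show that a counterexample with parameters $(s,R)$, $s\ge1$, yields one with parameters $(s-1,R^+)$, provided that $R^+\le(\log N)^{1/2}$. After $s$ steps we get $|\sum_{\cP}h|\ge Ne^{-R^+}$ for some $\cP$. If $c$ is small, this contradicts the second property of $h$.

We may assume that the group has step exactly $s$. The Fourier transform of $1_\cP$ has $L^1$ norm $O(\log N)$. So we may replace $1_\cP(n)$ by a phase $e(\vartheta n)$ and absorb this phase into $\chi$. By (a) and (b),
\begin{equation}\label{corr}
\Big|\sum_{n\le N}h(n)F(g(n)\Gamma)\Big|\ge Ne^{-R^+}
\end{equation}
for an element of $\cN_s(R^+)$ such that $g(0)$ is the identity and $F$ has a frequency $\xi$ of size at most $e^{R^+}$. If $\xi=0$, then $F$ descends to $G/G_{(s)}$ and we are done.

Let $\xi\ne0$. One of the two convolutions in $h$, with supports $[A]$ and $[B]$ say, also satisfies \eqref{corr}. Two applications of the Cauchy--Schwarz inequality give
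$$\Big|\E_{a,a'\in[A],\ b,b'\in[B]}\,F(g(ab)\Gamma)\,\overline{F(g(ab')\Gamma)}\ \overline{F(g(a'b)\Gamma)}\,F(g(a'b')\Gamma)\Big|\ge e^{-R^+}.$$
Let $(G_j)$ be the filtration of $G$ and $\kappa$ its degree. The sequence
$$\tilde g=(g(ab),g(ab'),g(a'b),g(a'b'))$$
is polynomial for the filtration $(G_{\lceil j/2\rceil}^4)_j$ of $G^4$, which has degree $2\kappa$. The function being averaged has frequency $(\xi,-\xi,-\xi,\xi)$. Since $A,B\ge N^\theta>e^{R^+}$, Theorem~B provides horizontal characters $\tilde\eta_i$ of $G^4$. Let $\eta_i$ be the restriction of $\tilde\eta_i$ to the first factor. If $w$ is killed by all $\eta_i$, then $(w,1,1,1)$ is killed by all $\tilde\eta_i$. Hence \eqref{comm} holds for $\xi$ and the $\eta_i$.

Write $\eta_i(g(n))=\sum_{j\ge1}\vartheta_{ij}n^j$. The coefficient of $(ab)^j$ in $\tilde\eta_i\circ\tilde g$ is $\vartheta_{ij}$, because the other three factors contribute different monomials. Passing from the binomial basis to the monomial basis, we find
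$$\|(2\kappa)!\,\vartheta_{ij}\|_{\R/\Z}\le e^{R^+}(AB)^{-j}.$$
As $AB\ge N/4$, the characters $(2\kappa)!\,\eta_i$ satisfy the hypotheses of Lemma~\ref{l1} with parameter $R^+$. We take this parameter so large that the error in that lemma changes \eqref{corr} by at most half. One of the resulting progressions gives the required counterexample.
\end{proof}

\begin{lemma}\label{l3}
There is $c\in(0,1/2)$ such that the following holds, with $E(N)=\exp(-(\log N)^c)$. If $h_1,\dots,h_r$ are supported in $[N]$ and bounded by $2\tau_k$, and one of them is $\theta$-balanced, then
$$\sum_{x\in\Z^m}\prod_{i=1}^rh_i(L_i(x))\ll N^mE(N).$$
\end{lemma}

\begin{proof}
Say that $h_1$ is balanced. Take a prime $P\in[CN,2CN]$ with $C$ large, and regard the $h_i$ as functions on $\mathbb F_P$. The image of $\Z^m$ in $\Z^r$ is the kernel of a surjective integer matrix. A vector of $[N]^r$ lies in this kernel if and only if it does so modulo $P$. Our sum is therefore $P^m\Pi(h_1,\dots,h_r)$, where
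$$\Pi(h_1,\dots,h_r)=\E_{x\in\mathbb F_P^m}\prod_ih_i(L_i(x)).$$
Suppose that $|\Pi|\ge e^{-R}$ with $R=(\log N)^c$. We shall replace $h_2,\dots,h_r$, one at a time, by functions $1_I\chi$, where $I\subset[P]$ is an interval, $\chi\in\cN_{r-1}(R^+)$ and $|\chi|\le1$, while keeping $|\Pi|\ge e^{-R^+}$.

To treat $h_i$, let $D(n)$ be the average of $\prod_{j\ne i}h_j(L_j(x))$ over the hyperplane $L_i(x)=n$, so that $\Pi=\E\,h_iD$. Each $L_j$ with $j\neq i$ is uniformly distributed on this hyperplane. H\"older's inequality thus gives $|D|\le(\log N)^{O(1)}\le e^R$, and the Cauchy--Schwarz inequality gives
$$\delta:=\E|D|^2=\Pi(h_1,\dots,\overline D,\dots,h_r)\ge e^{-R^+}.$$
Set the functions $h_j$, $j\ne i$, equal to zero where they exceed $M=e^{2R}/\delta$ in modulus. By the moment bounds, this changes the last expression by at most $e^RM^{-1}(\log N)^{O(1)}\le\delta/2$. The generalized von Neumann inequality for pairwise non-proportional forms \cite[Theorem 2.3]{GW} now gives
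$$\delta/2\le M^r\|D\|_{U^r(\mathbb F_P)}.$$
Cut $[P]$ into $O(1)$ intervals of length at most $P/2^r$. For one of them, $I$, the function $e^{-R}D1_I$ has $U^r$ norm at least $e^{-R^+}$. Theorem~A gives $|\E\,D1_I\chi|\ge e^{-R^+}$ with $\chi$ as required. This average is the value of $\Pi$ when $h_i$ is replaced by $1_I\chi$.

When all the replacements have been made, choose a basis of $\Z^m$ in which $L_1$ is a multiple of $x_1$. Fix $x_2,\dots,x_m$ so that the average over $x_1\in[P]$ is at least $e^{-R^+}$ in modulus. The representatives in $[P]$ of the $L_i(x)$ are affine functions of $x_1$ on each of $O(1)$ intervals. By (a), we obtain a progression $\cP\subset[N]$ and $\chi\in\cN_{r-1}(R^+)$ with $|\sum_\cP h_1\chi|\ge Ne^{-R^+}$. For small $c$ this contradicts Lemma~\ref{l2}.
\end{proof}

\subsection{Changing the shape of the box}

In this subsection and the next we assume that $r\ge2$ and $k_0=0$, and we count solutions with positive coordinates. Other signs are reduced to this case by changing the signs of the $L_i$.

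Put $Q=N^{1/(10k)}$. Take intervals $J_\nu\subset(0,1]$, a modulus $q\le Q^{1/4}$ and sets $\mathcal A_\nu\subset\Z/q\Z$. Let $\cZ(T)$ be the number of $y\in Y(\Z)$ such that $y_\nu\in T_\nu J_\nu$ and $y_\nu\bmod q\in\mathcal A_\nu$ for all $\nu$.

\begin{lemma}\label{l4}
Let $T$ and $T'$ be admissible, with the same $N$. Suppose that for each $\nu$ either $T_\nu=T'_\nu$ or $\min(T_\nu,T'_\nu)\ge Q$. Then, uniformly in the $J_\nu$, $q$ and the $\mathcal A_\nu$,
$$\cZ(T)=\cZ(T')+O(N^mE(N)).$$
\end{lemma}

\begin{proof}
Let $h_i(n)$ count the factorizations $n=y_{i1}\cdots y_{ik_i}$ allowed by $T$, and define $h_i'$ from $T'$ in the same way. Then $\cZ(T)=\sum_x\prod_ih_i(L_i(x))$. By telescoping and Lemma~\ref{l3}, it suffices to show that, for large $N$, each nonzero $h_i-h_i'$ is $\theta$-balanced with $\theta=1/(50k)$.

Since $\prod_jT_{ij}=\prod_jT'_{ij}$, the number $l$ of indices $j$ with $T_{ij}\ne T'_{ij}$ is at least two. Separating one of these variables from the others writes $h_i$ and $h'_i$ as convolutions of the required form.

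Now let $\cP$ be a progression of difference $q'$. If $q'>Q^{1/2}$, the divisor bound gives $\sum_\cP(h_i+h'_i)\ll NQ^{-1/4}$. If $q'\le Q^{1/2}$, fix the values of the variables whose size is unchanged, and the classes modulo $qq'$ of the other $l$ variables. After division by their sizes, these $l$ variables range over a region of $(0,1]^l$ defined by the $J_\nu$ and by two inequalities for their product. The region, the permitted classes and the product $N'$ of the $l$ sizes are the same for $T$ and for $T'$. In both cases the number of points in a class is
$$N'(qq')^{-l}\big(\vol(\text{region})+O(qq'/Q)\big).$$
Summing, we get $\sum_\cP(h_i-h'_i)\ll Nqq'/Q\le NQ^{-1/4}$.
\end{proof}

Order each monomial so that $T_{ik_i}$ is its largest size, and put
$$T'_{ij}=\min(T_{ij},Q)\quad(j<k_i),\qquad T'_{ik_i}=N\Big/\prod_{j<k_i}T'_{ij}.$$
Lemma~\ref{l4} applies to this pair. Let $u=(y_{ij})_{j<k_i}$, a vector of $k'=k-r$ coordinates, and let $d_i(u)=\prod_{j<k_i}y_{ij}$. Once $u$ is fixed, the last factors are $y_{ik_i}=L_i(x)/d_i(u)$. Define two functions:
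\begin{itemize}
\item $\delta(u)$ is the density of the $x\in\Z^m$ for which these quotients are integers and $y$ satisfies all the congruence conditions;
\item $v(w)=\vol\{x\in\R^m:L_i(x)\in d_i(w)J_{ik_i}\text{ for all }i\}$ if $w\in\prod_{j<k_i}J_{ij}$, and $v(w)=0$ otherwise.
\end{itemize}
For each of the at most $Q^k$ vectors $u$, we count the points of a convex set of diameter $O(N)$ that lie in given classes to a modulus at most $qQ^k$. The total error is $O(Q^{2k+1}N^{m-1})$. Therefore
\begin{equation}\label{model}
\cZ(T)=N^m\sum_u\delta(u)\,v(u/T')+O(N^mE(N)).
\end{equation}

\subsection{Mean values of the local densities}

The next lemma is a variant of Wintner's theorem in several variables; see \cite{To}. A dyadic box is a set $\prod_\nu(U_\nu,2U_\nu]$.

\begin{lemma}\label{l5}
\begin{enumerate}
\item Let $I$ be a set of at most two indices. Suppose that the only congruence conditions are $p\mid y_\nu$ for $\nu\in I$, where $p$ is a prime. Then the sum of $\delta(u)$ over any dyadic box is $O(p^{-|I|})$, and so is the $\varpi_p$-measure of the subset of $Y(\Z_p)$ defined by these conditions. Moreover $\varpi_p(Y(\Z_p))=1+O(p^{-2})$.
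\item Suppose that the conditions are $y\equiv a\bmod q$, with $q$ fixed. Then, as $\min U_\nu\to\infty$,
$$\frac1{\prod U_\nu}\sum_{u\le U}\delta(u)\prod_\nu u_\nu\longrightarrow\mathfrak S(q,a):=\prod_p\varpi_p\{y\in Y(\Z_p):y\equiv a\bmod q\Z_p\}.$$
\end{enumerate}
\end{lemma}

\begin{proof}
In both cases $\delta(u)=\prod_p\delta_p(u)$, where $\delta_p(u)$ is the corresponding measure in $\Z_p^m$. By the definition of $\varpi$, the $\varpi_p$-measure of the set of $y\in Y(\Z_p)$ satisfying the congruences is
\begin{equation}\label{loc}
\int_{\Z_p^{k'}}\delta_p(u)\prod_\nu|u_\nu|_p^{-1}\,du .
\end{equation}

Let $\delta_0(u)$ be the density of the $x$ with $d_i(u)\mid L_i(x)$ for all $i$. The function $\mathfrak g(u)=\delta_0(u)\prod u_\nu$ is multiplicative in $k'$ variables. Write $\mathfrak g(u)=\sum_{e\mid u}\mathfrak h(e)$. For $u=(p^{t_\nu})_\nu$, let $E_1\ge E_2$ be the two largest of the $r$ exponents $\sum_jt_{ij}$. Any two of the forms are independent, so
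\begin{equation}\label{two}
\delta_0(p^t)\le C_p\,p^{-E_1-E_2}.
\end{equation}
For large $p$ we may take $C_p=1$, and then equality holds when $E_2=0$.

The quantity $|t|-E_1-E_2$, where $|t|=\sum t_\nu$, is nondecreasing in $t$. Hence $|\mathfrak h(p^t)|\le2^{k'}C_p\,p^{|t|-E_1-E_2}$. For large $p$ we also have $\mathfrak h(p^t)=0$ when $t\ne0$ and $E_2=0$. There are at most $(E_1+1)^{k'}$ vectors $t$ with a given $E_1$. It follows that
\begin{equation}\label{wint}
\sum_{t\ne0}\frac{|\mathfrak h(p^t)|}{p^{|t|}}\ll p^{-2},\qquad\text{and so}\qquad\sum_e\frac{|\mathfrak h(e)|}{\prod e_\nu}<\infty .
\end{equation}
Consequently $\sum_{u\le U}\mathfrak g(u)\ll\prod U_\nu$, and the sum of $\delta_0$ over a dyadic box is $O(1)$. By \eqref{loc}, we also have $\varpi_p(Y(\Z_p))=\sum_t\mathfrak h(p^t)p^{-|t|}=1+O(p^{-2})$.

To finish part 1, write $u=p^tu'$ with $u'$ prime to $p$. Then $\delta(u)=\delta_p(p^t)\delta_0(u')$, so the sum over a dyadic box is $O(\sum_t\delta_p(p^t))$. The same sum bounds \eqref{loc}. The estimate \eqref{two} holds for $\delta_p(p^t)$ after we add $1$ to the $i$-th exponent whenever $(i,k_i)\in I$. With this modification, $\delta_p(p^t)=0$ unless $E_1+E_2\ge|I|$. Hence $\sum_t\delta_p(p^t)\ll p^{-|I|}$.

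For part 2, the product formula gives
$$\delta(u)\prod u_\nu=\Big(\prod_{p\mid q}\delta_p(u)\prod_\nu|u_\nu|_p^{-1}\Big)\sum_{e\mid u,\ (e,q)=1}\mathfrak h(e).$$
Split the average according to $e$ and to the part $b$ of $u$ composed of primes dividing $q$. For fixed $b$ and $e$ the summand is periodic, so its average tends to its Haar integral. This average is bounded, for every $U$, by $\delta_0(b)|\mathfrak h(e)|/\prod e_\nu$, which is summable by \eqref{two} and \eqref{wint}. By dominated convergence, the limit is the product of the integrals \eqref{loc}.
\end{proof}

\subsection{Proof of parts 1 and 2 of Theorem \ref{t1}}

Take $J_\nu=(0,\eps_\nu]$ in \eqref{model}. The set defining $v(w)$ is bounded and lies in each of $r$ slabs, so
$$v(w)\ll\min_i\eps_{ik_i}d_i(w)\le\prod_i\big(\eps_{ik_i}d_i(w)\big)^{1/r}.$$
We sum over dyadic boxes and use part 1 of Lemma~\ref{l5}. The free coordinates are then included trivially. For $0<\eps_\nu\le1$, $|I|\le2$ and $p\le Q^{1/4}$ (with no condition on $p$ if $I=\emptyset$), we obtain
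\begin{equation}\label{upper}
\#\{y\in Y^\circ(\Z):|y_\nu|\le\eps_\nu T_\nu\ \forall\nu,\ \ p\mid y_\nu\ \forall\nu\in I\}
\ll V(T)\Big(p^{-|I|}\prod_\nu\eps_\nu^{1/r}+E(N)\Big).
\end{equation}
This proves part 1, which is trivial when $N$ is bounded or $r=0$.

For part 2, multiplying $T$ by a fixed admissible vector reduces us to the case where $\phi$ is supported in $[-1,1]^k$ at the real place. Let $\mu_T$ be the measure on $[-1,1]^k\times\widehat\Z^k$ that gives mass $V(T)^{-1}$ to each point $(y/T,y)$ with $y\in Y^\circ(\Z)$ and $|y_\nu|\le T_\nu$.

Take intervals $J_\nu$ bounded away from $0$, and a class $a\bmod q$. The function $v(w)/\prod w_\nu$ is then Riemann integrable, and $\min T'_\nu\to\infty$. By \eqref{model} and part 2 of Lemma~\ref{l5},
$$N^{-m}\cZ(T)\longrightarrow\mathfrak S(q,a)\int v(w)\frac{dw}{\prod w_\nu}=\mathfrak S(q,a)\,\varpi_\infty\Big(Y(\R)\cap\prod J_\nu\Big).$$
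The free coordinates are independent of the others and are equidistributed. By \eqref{upper}, the $\mu_T$-mass within $\eps$ of a real coordinate hyperplane is $O(\eps^{1/r})+o(1)$. Hence $\mu_T$ converges weakly to the restriction of $\varpi_\infty\otimes\bigotimes_p\varpi_p$. This proves part 2 with $f$ replaced by $\prod_{p\le z,\,p\notin S}f_p$, for any fixed $z\ge\max S$.

By Lemma~\ref{l5} the Euler factors are $1+O(p^{-2})$. It therefore remains to show that the number of $y$ in the box having two coordinates divisible by some prime $p>z$ is $O(V(T)/z)+o(V(T))$.

Put $Z=E(N)^{-1/2}$. By \eqref{upper}, the primes $z<p\le Z$ contribute $O\big(V(T)(z^{-1}+E(N)^{1/2})\big)$. For $p>Z$ there are three cases.
\begin{itemize}
\item If both coordinates are free, the contribution is $O(V(T)/Z)$ by part 1.
\item If exactly one is free, it is $O(V(T)Z^{-1}\log N)$, since the other has $O(\log N)$ prime factors.
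\item If neither is free, then $p$ divides two of the nonzero integers $L_i(x)$, or $p^2$ divides one of them. This happens for $O(N^m/p^2)$ vectors $x$, hence for $O(N^m/Z)$ vectors in all. The Cauchy--Schwarz inequality and the moment bounds for $\tau_k$ give a contribution $O(V(T)Z^{-1/2}(\log N)^{O(1)})$.
\end{itemize}
Each of these is $o(V(T))$. When $r=0$, only equidistribution of the free coordinates and the bound $\sum_{p>z}p^{-2}\ll1/z$ are needed. \qed

\section{Proofs of Theorems \ref{t2} and \ref{t3}}

\subsection{The universal torsor}

The following lemma is a form over $\Q$ of the description of Cox rings in \cite{HS}. We include the short proof.

\begin{lemma}\label{l6}
The $D_\nu$ are finite in number and defined over $\Q$. They generate $\Pic X=\Pic X_{\overline\Q}$ and the effective cone. The Cox ring of $X$ is the coordinate ring of $Y_\Q$ for a system with $H_i=\{L_i=0\}$, and $y_\nu$ is a section with divisor $D_\nu$.
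\end{lemma}

\begin{proof}
As $\TT$ is split and acts effectively, $X$ contains an invariant open set $\TT\times X'$ with $X'$ open in $\PP^{m-1}$. So $X$ is rational and its Picard group is free. The divisors $D_{0j}$ lie outside this open set, so they are finite in number. Each is determined by its valuations on the $\TT$-eigenfunctions. These valuations vanish on invariant functions, and every weight is that of an eigenfunction defined over $\Q$. Hence $D_{0j}$ is Galois stable.

Let $x_1,\dots,x_m$ be the sections, of class $\mu$ say, that define $\pi$ and have no common divisorial zero. No $\pi^*Z$ is zero, since $X$ has no nonconstant regular function. The section $L_i(x)$ has divisor $\sum_jD_{ij}$, so we can scale the $y_\nu$ to satisfy \eqref{sys}. We choose the coordinates $x$ so that the lattice in Definition~\ref{d1} is primitive.

Work over $\overline\Q$. Every space of sections is spanned by $\TT$-eigenvectors, whose divisors are invariant. By Definition~\ref{d3}, the invariant prime divisors are the $D_\nu$ and the $\pi^*Z$ with $Z\ne H_1,\dots,H_r$. Each eigenvector is thus a monomial in the $y_\nu$ times a form in $x$. The $L_i$ span all linear forms, so the $y_\nu$ generate the Cox ring. This gives the assertions on $\Pic X$ and on the effective cone, and a surjection from $\Q[Y]$ onto the Cox ring.

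The ring $\Q[Y]$ is free over $\Q[x]$ and becomes a domain when the $L_i$ are inverted. So it is a domain, of dimension $k+m-r$. A linear relation among the classes of the $D_\nu$ is the divisor of an eigenfunction, and those of weight zero are monomials in the $L_i/L_1$ up to constants. Hence $\rho\ge k-(r-1)-\dim\TT$. The Cox ring has dimension $\dim X+\rho\ge k+m-r$, so the surjection is an isomorphism.
\end{proof}

Let $\GG\simeq\GG_m^\rho$ be the torus with character group $\Pic X$. Let $\cT\subset Y$ be the open set where some monomial of a fixed very ample degree is nonzero. Then $\cT\to X$ is a $\GG$-torsor \cite[\S1.6]{ADHL}, and $Y^\circ$ is the preimage of $U$. For each $\nu$, one of these monomials does not involve $y_\nu$, because a very ample class has no base component.

The form $\varpi$ is the residue form of the complete intersection \eqref{sys}. It therefore has no zero or pole on the smooth variety $\cT$, and its degree is the anticanonical class:
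$$-K=m\mu+\sum_jD_{0j}=\frac mr\sum_{i\ge1,\,j}D_{ij}+\sum_jD_{0j}.$$
All coefficients are positive, so $-K$ is big. For $\beta\in\Hom(\Pic X,\R)$, let $e^\beta\in\GG(\R)$ be the element that multiplies $y_\nu$ by $e^{\la D_\nu,\beta\ra}$. If $\beta\in\sigma$, then the vector $T=e^\beta$ is admissible and $V(T)=e^{\la-K,\beta\ra}$.

\subsection{Heights and measures}

We follow the method of Salberger \cite{Sa}. For every prime $p$ we choose a compact open set $\Omega_p\subset\cT(\Q_p)\cap Y(\Z_p)$ that meets each fibre of $\cT(\Q_p)\to X(\Q_p)$ in exactly one $\GG(\Z_p)$-orbit.
\begin{itemize}
\item Outside a finite set $S$, the torsor has a good model over $\Z_p$. We take for $\Omega_p$ the set of $y\in Y(\Z_p)$ at which one of the above monomials is a unit. Then $f_p=1_{\Omega_p}$ is as in Definition~\ref{d2}.
\item For $p\in S$, take the $\GG(\Z_p)$-saturation of a continuous section over $X(\Q_p)$. Multiply it by the value at a high power of $p$ of a cocharacter in the interior of $\sigma$, so that it becomes integral.
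\end{itemize}
Since $\GG(\Z)=\{\pm1\}^\rho$ and $\Q$ has class number one, each $P\in U(\Q)$ has exactly $2^\rho$ lifts $y\in Y^\circ(\Z)$ that lie in every $\Omega_p$.

Metrics on a basis of $\Pic X$ give a continuous proper map $\ell:\cT(\R)\to\Hom(\Pic X,\R)$, invariant under $\{\pm1\}^\rho$, with $\ell(e^\beta y)=\ell(y)+\beta$. Define reference adelic metrics as follows. A section $F$ of class $D$ has norm $|F(y)|_p$ at the image of $y\in\Omega_p$, and norm $|F(y)|e^{-\la D,\ell(y)\ra}$ at the image of $y\in\cT(\R)$. For an arbitrary adelic metric on $\cL$, and a lift $y$ of $P$ as above, the product formula gives
\begin{equation}\label{height}
\log H_\cL(P)=\la\cL,\ell(y)\ra+\Phi(P).
\end{equation}
Here $\Phi$ is continuous on $X(\A)$ and depends on finitely many places. We enlarge $S$ to include the finite ones.

We identify the sections of $-K$ with functions on $\cT$ by means of $\varpi$. Let $\omega_v$ and $\tau_0$ be the measures of the reference metric. In a local trivialization of the torsor, $\varpi_v$ is the product of $\omega_v$ and the Haar measure $|dg/g|_v$ of $\GG(\Q_v)$, multiplied by the norm of $\varpi$. This norm is $1$ on $\Omega_p$ and $e^{\la-K,\ell\ra}$ at the real place. Thus the image of $\varpi_p|_{\Omega_p}$ in $X(\Q_p)$, and the image of $\varpi_\infty$ under the projection to $X(\R)$ and $\ell$, are respectively
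\begin{equation}\label{push}
(1-1/p)^\rho\,\omega_p\qquad\text{and}\qquad2^\rho\,\omega_\infty\otimes e^{\la-K,\gamma\ra}d\gamma .
\end{equation}
The Tamagawa measure of the metric on $-K$ in \eqref{height} is $\tau=e^{-\Phi}\tau_0$. Its total mass is positive, since $X$ is smooth with rational points and the Euler product converges absolutely.

\subsection{Proof of Theorem \ref{t3}}

By \eqref{height}, $\mathbf h(P)=\ell(y)+\mathbf\Phi(P)$ with $\mathbf\Phi$ continuous and vector-valued. Apply Theorem~\ref{t1} with $T=e^\beta$, $f_p=1_{\Omega_p}$ and
$$\phi(z,y_S)=1_{\mathcal D}\big(\ell(z)+\mathbf\Phi(z,y_S)\big)\prod_{p\in S}1_{\Omega_p}(y_p).$$
By \eqref{push}, the number of points is asymptotic to
$$e^{\la-K,\beta\ra}\iint1_{\mathcal D}(\gamma+\mathbf\Phi(P))\,e^{\la-K,\gamma\ra}\,d\gamma\,d\tau_0(P).$$
The substitution $\gamma\mapsto\gamma-\mathbf\Phi(P)$ gives the theorem. \qed

\subsection{Proof of Theorem \ref{t2}}

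Write $a=a(\cL)>0$, $b=b(\cL)\ge1$ and $\lambda=\log B$. By density, it suffices to treat functions $\varphi\ge0$ that depend only on the places in $S\cup\{\infty\}$, after enlarging $S$. For $w\in C_c(\R)$ we study
$$M(\lambda)=\sum_{P\in U(\Q)}\varphi(P)\,w(\log H_\cL(P)-\lambda).$$
Fix a continuous, compactly supported $\psi\ge0$ on $\Hom(\Pic X,\R)$ with integral $1$. Lifting the points and inserting $1=\int\psi(\ell(y)-\beta)\,d\beta$, we get
\begin{equation}\label{M}
M(\lambda)=\int e^{\la-K,\beta\ra}\,\Theta(\beta,\la\cL,\beta\ra-\lambda)\,d\beta,
\end{equation}
where
\begin{gather*}
\Theta(\beta,u)=2^{-\rho}e^{\la K,\beta\ra}\sum_{y\in Y^\circ(\Z)}\phi_u(e^{-\beta}y,y)\prod_{p\notin S}1_{\Omega_p}(y),\\
\phi_u(z,y_S)=\psi(\ell(z))\,\varphi(z,y_S)\,w\big(u+\la\cL,\ell(z)\ra+\Phi(z,y_S)\big)\prod_{p\in S}1_{\Omega_p}(y_p).
\end{gather*}
The functions $\phi_u$ are continuous, uniformly bounded, and supported in a fixed compact set. The coordinates of $y$ are nonzero integers. So $\Theta(\beta,u)=0$ unless
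\begin{equation}\label{supp}
|u|\le C\qquad\text{and}\qquad\la D_\nu,\beta\ra\ge-C\quad\text{for all }\nu .
\end{equation}
By part 1 of Theorem~\ref{t1}, applied with $T=e^{\beta+\beta_*}$ for a fixed $\beta_*$ deep inside $\sigma$, the function $\Theta$ is bounded. By part 2 and \eqref{push}, as $\min_\nu\la D_\nu,\beta\ra\to\infty$ it tends to
\begin{equation}\label{Theta}
\Theta_\infty(u)=\iint\psi(\gamma)e^{\la-K,\gamma\ra}\varphi(P)\,w\big(u+\la\cL,\gamma\ra+\Phi(P)\big)\,d\gamma\,d\tau_0(P).
\end{equation}

\medskip\noindent{\bf Existence of the limit.}
Let $I$ be the set of $\nu$ for which $D_\nu$ lies in the smallest face of the effective cone containing $a\cL+K$. Let $W$ be the common kernel of these $D_\nu$. It has dimension $b$ and is spanned by a face of $\sigma$. The class $a\cL+K$ is a combination of the $D_\nu$, $\nu\in I$, with strictly positive coefficients.

The class $\cL$ is positive on $\sigma\setminus\{0\}$. We can therefore choose $\beta_0\in W$ with $\la\cL,\beta_0\ra=1$, and a complement $W'$ of $W$ contained in $\ker\cL$. Substitute
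$$\beta=(\lambda+u)\beta_0+\lambda\gamma+\beta',\qquad\gamma\in W\cap\ker\cL,\quad\beta'\in W'.$$
With suitably normalized Lebesgue measures, \eqref{M} becomes
\begin{equation}\label{M2}
\frac{M(\lambda)}{e^{a\lambda}\lambda^{b-1}}=\iiint e^{au-\la a\cL+K,\beta'\ra}\,\Theta(\beta,u)\,du\,d\gamma\,d\beta' .
\end{equation}
Let $\lambda\ge1$. On the set \eqref{supp} we have $|\beta|\ll\lambda$, so $\gamma$ is bounded. We also have $\la a\cL+K,\beta'\ra\ge c_1|\beta'|-O(1)$ with $c_1>0$. The integrand in \eqref{M2} thus has an integrable majorant independent of $\lambda$.

Fix $u$, $\gamma$ and $\beta'$, and let $\lambda\to\infty$. If $\la D_\nu,\beta_0+\gamma\ra<0$ for some $\nu$, then $\Theta$ eventually vanishes. Apart from a null set of $\gamma$, the remaining case is that $\la D_\nu,\beta_0+\gamma\ra>0$ for all $\nu\notin I$. Then $T=e^{\beta-\beta'}$ satisfies $T_\nu=1$ for $\nu\in I$ and $T_\nu\to\infty$ for $\nu\notin I$. The coordinates $y_\nu$, $\nu\in I$, take values in a fixed finite set. We fix these values and add their prime factors to $S$.

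If $\mu$ vanishes on $W$, then only free coordinates remain. Otherwise every monomial in \eqref{sys} keeps at least one variable. Dividing by the fixed factors and taking the primitive lattice, we obtain a new system, for which the remaining $T_\nu$ are admissible with the same $V(T)$. In either case, part 2 of Theorem~\ref{t1}, applied to $\phi_u(e^{-\beta'}\,\cdot\,,\,\cdot\,)$, shows that $\Theta(\beta,u)$ converges.

By dominated convergence, \eqref{M2} has a limit $\mathfrak m(w)$. The functional $\mathfrak m$ is linear and nonnegative. Replacing $w$ by $w(\cdot-t)$ amounts to replacing $\lambda$ by $\lambda+t$, and so multiplies $\mathfrak m(w)$ by $e^{at}$. By the uniqueness of Haar measure,
$$\mathfrak m(w)=c_\varphi\int w(u)e^{au}\,du\qquad\text{with }c_\varphi\ge0 .$$

\medskip\noindent{\bf Positivity.}
Take $\varphi=1$ and $w\ge0$ nonzero. Then $\Theta_\infty$ is positive on some interval. For $u$ in this interval, $\Theta(\beta,u)\ge\Theta_\infty(u)/2$ once all the $\la D_\nu,\beta\ra$ are large enough. For large $\lambda$ this applies whenever $\beta_0+\gamma$ is in the relative interior of $\sigma\cap W$ and the $\la D_\nu,\beta'\ra$, $\nu\in I$, are large. Such triples $(u,\gamma,\beta')$ form a set of positive measure. Hence $c_\varphi>0$ for $\varphi=1$.

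\medskip\noindent{\bf Removal of the smoothing.}
By \eqref{M} and \eqref{supp}, the height is bounded below on $U(\Q)$, and only finitely many points have bounded height. By \eqref{M2}, there are $O(e^{a\lambda}\lambda^{b-1})$ points with $\log H_\cL\in[\lambda,\lambda+1]$. So the points with $\log H_\cL\le\lambda-A$ contribute $O(e^{-aA}e^{a\lambda}\lambda^{b-1})$. We approximate $1_{[-A,0]}$ from above and from below by continuous functions, and let $A\to\infty$. This gives
$$\sum_{P\in U(\Q),\ H_\cL(P)\le B}\varphi(P)=\big(c_\varphi/a+o(1)\big)B^a(\log B)^{b-1},$$
which proves part 1.

\medskip\noindent{\bf The anticanonical constant.}
For $\cL=-K$ we have $a=1$, $b=\rho$, $I=\emptyset$ and $W'=0$. The set of $\gamma$ with $\beta_0+\gamma\in\sigma$ has measure $\alpha(X)$, by the definition of $\alpha(X)$ and polar coordinates. By \eqref{M2} and \eqref{Theta},
$$\mathfrak m(w)=\alpha(X)\int e^u\Theta_\infty(u)\,du=\alpha(X)\int\varphi\,e^{-\Phi}\,d\tau_0\int w(u)e^u\,du .$$
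Thus $c_\varphi=\alpha(X)\int\varphi\,d\tau$, which proves part 2. \qed

\section{Proofs of Corollaries \ref{c1}, \ref{c2} and \ref{c3}}

\subsection{Proof of Corollary \ref{c1}}
Condition 1 of Definition~\ref{d3} is empty for $m=2$, and condition 2 is assumed. Since $X$ contains an open set $\TT\times X'$, only finitely many fibres are geometrically reducible. They lie over rational points, because their components are defined over $\Q$. This is condition 3. \qed

\subsection{Proof of Corollary \ref{c2}}
At each stage the strict transform of $E_0$ is isomorphic to $\PP^{m-1}$. The next centre is therefore smooth, of codimension two, and fixed by the fibrewise action of $\GG_m$. So $X_r$ is smooth and projective, has Picard rank $r+2$, and carries this action.

The $i$-th exceptional divisor $F_i$ dominates $H_i$. At the generic point of the $i$-th centre, the earlier blow-ups are isomorphisms and $\pi^*H_i$ is smooth. Hence $\pi^*H_i$ on $X_r$ is the sum of $F_i$ and one strict transform, each with multiplicity one. The pull-backs of all other prime divisors are integral. The action is thus reduced. \qed

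\subsection{Proof of Corollary \ref{c3}}
Apply Theorem~\ref{t1} with $m=2$, $k_0=0$, $k_i=2$, $L_i(x)=x_1+(i-1)x_2$ and $T_\nu=B$. Take $f=1$, and let $\phi$ be the indicator function of $(0,1]^{2r}$. Then $V(T)=B^4$, and all the local factors are positive. \qed

\section{Explicit computations of the constants}

\subsection{The constants in Corollary \ref{c2} for surfaces}
Let $m=2$ and $r\ge2$, and label the sections so that $E_\infty^2=-l$. The classes $\mu,F_1,\dots,F_r,E_\infty$ form a basis of $\Pic X_r$, and
$$E_0=E_\infty+l\mu-\sum_iF_i,\qquad-K=2\mu+E_0+E_\infty.$$
In the dual coordinates $(t,\beta_1,\dots,\beta_r,s)$, the cone $\sigma$ is given by $0\le\beta_i\le t$ and $s\ge\max(0,\sum\beta_i-lt)$. Integrating over $s$, putting $\beta_i=tu_i$ and integrating over $t$, we find
$$\alpha(X_r)=\frac1{2(r+1)}\int_{[0,1]^r}\frac{du_1\cdots du_r}{\big(2+|u_1+\dots+u_r-l|\big)^{r+1}} .$$
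For $r=4$ and $l=2$ the integral equals $1/72$, so $\alpha=1/720$. This agrees with the value given by \cite{DJT} for a split quartic del Pezzo surface of type $2\mathbf A_1$.

For all but finitely many $p$ we have $\#X_r(\mathbb F_p)=p^2+(r+2)p+1$. The corresponding factor of $\tau(X_r(\A))$ is
$$\Big(1-\frac1p\Big)^{r+2}\Big(1+\frac{r+2}p+\frac1{p^2}\Big).$$

\subsection{The constant in Corollary \ref{c3}}
Integrating first over the variables $y_{i1}$ gives $C_r=\sigma_\infty\prod_p\sigma_p$, where
$$\sigma_\infty=\int_{0<L_i(x)\le1}\ \prod_{i=1}^r\log\frac1{L_i(x)}\,dx,\qquad
\sigma_p=\Big(1-\frac1p\Big)^r\int_{\Z_p^2}\prod_{i=1}^r\big(1+v_p(L_i(x))\big)\,dx .$$
For $p\ge r$, at most one $L_i(x)$ is divisible by $p$ when $x$ is primitive. Separating the exact power $p^j$ that divides $x$, we obtain
$$\sigma_p=\Big(1-\frac1p\Big)^r\sum_{j\ge0}\frac{(1-p^{-2})(j+1)^r+r\,p^{-1}(j+1)^{r-1}}{p^{2j}} .$$

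\end{document}
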